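\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\aff}{aff}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\title{On the Erd\H os--Purdy problem: a short proof of a stronger bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Erd\H os and Purdy and of Agarwal and Sharir predicts that, in even dimension $d\ge4$, a simplex with $k\le d$ vertices has $O(n^{d/2})$ congruent copies in any set of $n$ points. Frankl and Kupavskii proved the bound $O(n^{5d/8+k/8+\eps})$ by means of cuttings and a family of linear programs. We give a short, self-contained double counting proof of the stronger bound $O(n^{(d+1)/2})$, for all $d$ and all $k\le d+1$. It uses only elementary linear algebra, a random ordering and the Cauchy--Schwarz inequality.
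\end{abstract}

\section{Introduction}

In 1946, Erd\H os \cite{Erdos} asked how often one distance can occur among $n$ points in the plane. From the fact that two circles meet in at most two points, he deduced the bound $O(n^{3/2})$. In this paper we extend his bound to simplices in every dimension.

A \emph{$k$-vertex simplex} is a set of $k$ affinely independent points. Let $\mathrm{C}(d,k,n)$ be the largest number of pairwise congruent $k$-vertex simplices contained in an $n$-point subset of $\R^d$. The following conjecture is formulated as in \cite{FK}.

\begin{conjecture}[Erd\H os and Purdy \cite{EP}, Agarwal and Sharir \cite{AS}]\label{conj}
Let $d\ge 4$ and $k\le d$. Then $\mathrm{C}(d,k,n)$ is $O_d(n^{d/2})$ in even dimensions and $O_d(n^{d/2-1/6})$ in odd dimensions.
\end{conjecture}

The exponent $d/2$ comes from the Lenz construction. For even $d$, take $d/2$ circles of radius $1/\sqrt2$ about the origin in mutually orthogonal planes, and inscribe $\lfloor n/(2d)\rfloor$ squares in each. Selecting a vertex or a side of a square on every circle produces a regular simplex of edge length $1$. Hence $\mathrm{C}(d,k,n)=\Omega_d(n^{d/2})$ for $d/2\le k\le d$.

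For $k\le d/2$ the conjecture follows from the trivial bound $n^k$. Precise counts of regular simplices in that range were recently obtained by Clemen, Dumitrescu and Liu \cite{CDL} and by Clemen and Liu \cite{CL}. For larger $k$, Agarwal and Sharir \cite{AS} settled several cases in small dimensions, and Frankl and Kupavskii \cite{FK} the case $k=\lfloor d/2\rfloor+1$, up to a factor $n^{\eps}$. The best general bound that we know of is the main theorem of \cite{FK}.

\begin{thm}[Frankl and Kupavskii \cite{FK}]\label{thmFK}
If $d\ge4$ and $k\le d+1$, then $\mathrm{C}(d,k,n)=O_{d,\eps}\big(n^{\frac58d+\frac18k+\eps}\big)$ for every $\eps>0$.
\end{thm}

We prove the following.

\begin{theorem}\label{main}
For all positive integers $d,k,n$ with $k\le d+1$,
\[\mathrm{C}(d,k,n)\le (4d+4)^{k/2}\,n^{(d+1)/2}.\]
\end{theorem}

This implies Theorem~\ref{thmFK} in its whole range, because the constant is bounded in terms of $d$, and
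\[\Big(\frac58d+\frac18k\Big)-\frac{d+1}{2}=\frac{d+k-4}{8}>0\qquad\text{for } d\ge4.\]
We do not prove Conjecture~\ref{conj}. Our exponent exceeds the conjectured one by $1/2$ for even $d$ and by $2/3$ for odd $d$, whereas in Theorem~\ref{thmFK} the excess grows linearly with $d$.

\bigskip
\noindent\textbf{Cuttings and double counting}\smallskip

The proof in \cite{FK} builds on \cite{AS}. Cuttings for arrangements of spheres give a recurrence for each weighted graph describing a possible Lenz-type degeneracy. The exponents are bounded through linear programs, and the recurrences are solved by nested inductions. None of these steps is needed here. We do not partition space or classify degeneracies. Instead, we attach to a copy of the simplex an alternative for each of its vertices, and show that the resulting $2k$ points can be recovered, up to boundedly many possibilities, from at most $d+1$ of them.

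The argument has several precedents. For $d=k=2$ it is essentially the count of paths of length two behind Erd\H os's bound. The replacement of vertices is modelled on the Steinitz exchange lemma. Choosing a vertex of a clique afresh, given the earlier ones, is common in entropy proofs (see, e.g., Chao and Yu \cite{CY}), and weighting the leaves of a tree by products of branching numbers is the idea of Knuth's estimator \cite{Knuth}. Lemma~\ref{weights} is the affine case of a known matroid inequality, whose version for graphs is familiar from the work of Bencz\'ur and Karger \cite{BK}. We prove it by the random ordering argument used for the Caro--Wei bound \cite{AlonSpencer}.

A closely related question was studied by Slavov \cite{Slavov}, who counts the bases with a given Gram matrix among $n$ vectors in a $d$-dimensional space, over any field of characteristic other than $2$. He proves the bound $O(n^{d/2})$ for $d=2,3$, and for all $d$ assuming a conjectural Brascamp--Lieb inequality. For orthonormal bases of $\R^d$ he derives it unconditionally from a known inequality on $\mathrm{SO}(d)$. We do not use these results.

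\bigskip
\noindent\textbf{Structure}
\begin{itemize}
\item Section~\ref{further} states two by-products of the method.
\item Section~\ref{hulls} contains two lemmas and an overview of the proof.
\item Section~\ref{proofmain} proves Theorem~\ref{main}, and with it Theorem~\ref{thmFK}.
\item Section~\ref{prooffurther} derives the by-products.
\end{itemize}

\subsection{Further results}\label{further}

Our proof allows some vertices to be held fixed. This improves the bound $O_{d,\eps}(n^{3d/4+2+\eps})$ given in \cite{FK} for similar simplices. It also confirms Conjecture~\ref{conj} in even dimensions for sets that lie on a sphere, as the Lenz construction does.

\begin{theorem}\label{extra}
Let $P\subset\R^d$ be a set of $n$ points and let $\Delta$ be a simplex in $\R^d$.
\begin{enumerate}
\item The set $P$ contains $O_d(n^{(d+3)/2})$ simplices similar to $\Delta$.
\item If $P$ lies on a sphere, then it contains $O_d(n^{d/2})$ simplices congruent to $\Delta$.
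\end{enumerate}
\end{theorem}

\section{Affine hulls}\label{hulls}

We write $\aff Q$ for the affine hull of $Q$. A \emph{flat} is an affine subspace of $\R^d$ or the empty set. For a finite set $A\subset\R^d$ and a point $p\in A$, put
\[w(p,A):=\min\big\{|A\setminus F| : F \text{ is a flat and } p\notin F\big\}.\]
Note that $w(p,A)\ge1$, since $p\in A\setminus F$ for every such $F$.

\begin{lemma}\label{weights}
Every finite set $A\subset\R^d$ satisfies $\displaystyle\sum_{p\in A}\frac1{w(p,A)}\le d+1$.
\end{lemma}

\begin{proof}
Order $A$ uniformly at random, and call a point \emph{new} if it is outside the affine hull of its predecessors. At most $d+1$ points are new. Given $p\in A$, fix a flat $F$ attaining the minimum in the definition of $w(p,A)$. With probability $1/w(p,A)$, the point $p$ comes first among the points of $A\setminus F$. In that case all its predecessors lie in $F$, so $p$ is new. The lemma follows by linearity of expectation.
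\end{proof}

The second lemma generalises the fact that two circles meet at most twice.

\begin{lemma}\label{two}
Let $Q\subset\R^d$ be finite and let $y\in\R^d$. At most two points of $\aff(Q\cup\{y\})$ have prescribed distances to all the points of $Q$.
\end{lemma}

\begin{proof}
We may assume that $Q\neq\emptyset$ and that there is a solution $z$. If $z'$ is another one, then $Q$ lies in the perpendicular bisector of $z$ and $z'$, so the line $zz'$ is orthogonal to $\aff Q$. As $\aff Q$ has codimension at most one in $\aff(Q\cup\{y\})$, the latter flat contains at most one such line through $z$. Thus the solutions are collinear. They are also equidistant from any given point of $Q$, so there are at most two of them.
\end{proof}

\subsection{Overview of the proof}

Build a copy $x=(x_1,\dots,x_k)$ of the simplex one vertex at a time. Suppose, for the sake of motivation, that there are always exactly $D_j$ candidates for the $j$-th vertex, so that there are $t=D_1\cdots D_k$ copies. At each step, pick a second candidate $y_j$ as well, but continue the construction from $x_j$. There are $t^2$ pairs $(x,y)$, so we would like to describe such a pair by $d+1$ points.

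To do so, we exchange $x_k,\dots,x_1$ in turn for $y_k,\dots,y_1$, keeping the current set of points affinely independent. If $x_j$ is still in the affine hull after its exchange, then Lemma~\ref{two} recovers it and we can forget it. Otherwise we put it back. An independent set never has more than $d+1$ points, which gives the desired description. The only restriction is that $y_j$ must avoid a flat that misses $x_j$. For this reason we replace $D_j$ by the quantity $w$, and Lemma~\ref{weights} shows that this costs only a constant factor.

\section{Proof of Theorem~\ref{main}}\label{proofmain}

\subsection{Notation}

Fix a set $P\subset\R^d$ of $n$ points and a $k$-vertex simplex, and let $\ell_{ij}$ be the distance between its $i$-th and $j$-th vertices. It suffices to bound the size of
\[T:=\big\{x=(x_1,\dots,x_k)\in P^k : \|x_i-x_j\|=\ell_{ij}\text{ for all } i<j\big\}.\]
The entries of each $x\in T$ are affinely independent. Given $x_1,\dots,x_{j-1}$, the set of candidates for the $j$-th vertex is
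\[N_j=N_j(x_1,\dots,x_{j-1}):=\big\{p\in P : \|x_i-p\|=\ell_{ij}\text{ for all } i<j\big\}.\]
Thus $N_1=P$, and $x\in T$ if and only if $x_j\in N_j$ for every $j$. For $x\in T$, put
\[W(x):=\prod_{j=1}^k w(x_j,N_j).\]

\subsection{The double count}

\begin{claim}\label{c1}
$\sum_{x\in T}1/W(x)\le(d+1)^k$.
\end{claim}

\begin{proof}
Since $N_j$ depends only on $x_1,\dots,x_{j-1}$, the left-hand side equals the nested sum
\[\sum_{x_1\in N_1}\frac1{w(x_1,N_1)}\sum_{x_2\in N_2}\frac1{w(x_2,N_2)}\ \cdots\sum_{x_k\in N_k}\frac1{w(x_k,N_k)}.\]
Apply Lemma~\ref{weights} to each sum, starting with the innermost.
\end{proof}

\begin{claim}\label{c2}
$\sum_{x\in T}W(x)\le 4^kn^{d+1}$.
\end{claim}

\begin{proof}
Starting from $x\in T$, we construct lists $B_k,B_{k-1},\dots,B_1$, in this order. The list $B_j$ will consist of one or two points of $N_j$. We maintain the following property, which holds for $j=k$.
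\begin{itemize}
\item[$(I_j)$] The sequence formed by $x_1,\dots,x_j$ and the entries of $B_{j+1},\dots,B_k$ is affinely independent.
\end{itemize}

\textbf{Round $j$} (for $j=k,k-1,\dots,1$). Let $Q_j$ consist of $x_1,\dots,x_{j-1}$ and the entries of $B_{j+1},\dots,B_k$. By $(I_j)$, the flat $\aff Q_j$ misses $x_j$. Hence there are at least $w(x_j,N_j)$ points
\[y_j\in N_j\setminus\aff Q_j.\]
Choose any one of them, and put
\[B_j:=\begin{cases}(y_j)&\text{if } x_j\in\aff(Q_j\cup\{y_j\}),\\ (y_j,x_j)&\text{otherwise.}\end{cases}\]
When the entries of $B_j$ are added to $Q_j$ one at a time, each enlarges the affine hull. So $(I_{j-1})$ holds.

\smallskip
\textbf{Counting.} Call a pair $(x,y)$ a \emph{run} if $x\in T$ and $y=(y_1,\dots,y_k)$ is a possible outcome of these choices, and call $(B_1,\dots,B_k)$ its \emph{code}. There are at least $\sum_{x\in T}W(x)$ runs. By $(I_0)$, a code has at most $d+1$ entries in total. The lengths of its lists can be chosen in at most $2^k$ ways, so there are at most $2^kn^{d+1}$ codes. It remains to show that each code comes from at most $2^k$ runs.

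\smallskip
\textbf{Decoding.} The first entries of the lists give $y$. We recover $x_1,x_2,\dots,x_k$ in this order, with at most two possibilities at each step. Suppose that $x_1,\dots,x_{j-1}$ are known, so that $Q_j$ is known as well. If $B_j$ has two entries, then $x_j$ is the second. Otherwise $x_j\in\aff(Q_j\cup\{y_j\})$, and we know the distance from $x_j$ to every point of $Q_j$. Indeed, for $i<j$ its distance to $x_i$ is $\ell_{ij}$, and for $i>j$ its distance to each entry of $B_i$ is $\ell_{ji}$, because these entries belong to $N_i$. By Lemma~\ref{two}, there are at most two possibilities for $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Cauchy--Schwarz inequality and the two claims,
\[|T|^2\le\Big(\sum_{x\in T}\frac1{W(x)}\Big)\Big(\sum_{x\in T}W(x)\Big)\le(4d+4)^k\,n^{d+1}.\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{extra}}\label{prooffurther}

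Let $s\le k$ and fix points $x_1,\dots,x_s\in\R^d$, not necessarily in $P$. Let $T'$ be the set of their extensions $(x_1,\dots,x_k)$ with $x_{s+1},\dots,x_k\in P$ and $\|x_i-x_j\|=\ell_{ij}$ for all $i<j$. Then
\begin{equation}\label{pinned}
|T'|\le(4d+4)^{k/2}\,n^{(d+1-s)/2}.
\end{equation}
To see this, repeat the proof in Section~\ref{proofmain}, taking the product in $W(x)$ over $j>s$ only and stopping after round $s+1$. The code is now $(B_{s+1},\dots,B_k)$, and by $(I_s)$ it has at most $d+1-s$ entries. So Claim~\ref{c2} holds with $n^{d+1-s}$ in place of $n^{d+1}$, while the bound of Claim~\ref{c1} and the final step are unchanged.

\begin{proof}[Proof of Theorem~\ref{extra}]
For part 1, we may assume that $\Delta$ has at least two vertices. The first two vertices of a similar copy can be chosen in at most $n^2$ ways, and they determine all its edge lengths. By \eqref{pinned} with $s=2$, each choice has $O_d(n^{(d-1)/2})$ extensions.

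For part 2, define $T$ as in Section~\ref{proofmain} and place the origin at the centre of the sphere. The radius and the distances $\ell_{ij}$ determine all inner products $\langle x_i,x_j\rangle$, so all $x\in T$ satisfy the same linear relations. Hence there is a set $J$ of indices such that, for every $x\in T$, the vectors $(x_j)_{j\in J}$ are linearly independent and determine $x$. Together with the origin they form a simplex whose edge lengths do not depend on $x$. Applying \eqref{pinned} to this simplex, with $s=1$ and the origin as the fixed vertex, gives $|T|=O_d(n^{d/2})$.
\end{proof}

\end{document}
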